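\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[margin=25truemm]{geometry}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}[defn]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}

\newcommand{\D}{\mathrm{D}^{\mathrm b}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Filt}{\mathrm{Filt}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\tSpec}{\mathrm{Spec}_{\triangle}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
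\newcommand{\ang}[1]{\langle #1\rangle}

\title{A Torelli theorem for lattices of thick subcategories on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth complex projective curve of genus at least two is determined, up to an automorphism of the base field, by the partially ordered set of thick subcategories of its derived category.
The reconstruction uses no tensor product, Serre functor or structure sheaf.
In genus zero and one the same partially ordered set depends only on the genus, so we obtain a complete classification of these lattices for complex curves.

We also prove that a curve of genus at least two is determined by the set of its stable vector bundles together with the relation \(\Hom(A,B)\neq 0\).
Both results hold over every uncountable algebraically closed field of characteristic zero.
\end{abstract}

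\section{Introduction}

In 2001, Bondal and Orlov showed that a smooth projective variety \(X\) with ample or anti-ample canonical bundle can be recovered from its derived category \(\D(X)\) \cite{BO}.
Several later reconstruction theorems start from the lattice \(\Th(X)\) of thick subcategories of \(\D(X)\), and each of them uses some further structure.
Thomason \cite{Th} and Balmer \cite{Ba} use the tensor product.
Matsui \cite{Ma} builds a topological space \(\tSpec\D(X)\) from the lattice alone.
Hirano and Ouchi \cite{HO} locate \(X\) inside this space by means of the Serre functor, and Ito and Matsui \cite{IM} use a structure sheaf on it to reprove the theorem of Bondal and Orlov.
Other spaces built from the lattice are studied by Gratz and Stevenson \cite{GS}.

This leaves the problem of whether the lattice itself determines the variety.
The problem is sharpest for curves.
In dimension at least two, a normal complex projective variety is determined by its Zariski topology, by the work of Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS}.
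It is therefore determined by the sublattice of tensor ideals.
All smooth complex curves are homeomorphic, so for them this sublattice carries no information.

For curves of genus at most one the whole lattice is known, and it does not see the \(j\)-invariant of an elliptic curve.
In higher genus, Elagin and Lunts \cite{EL} described each finitely generated proper thick subcategory in terms of a quiver.
The way in which these subcategories fit together is much less understood.
For instance, Hirano and Ouchi point out that the Matsui spectrum of such a curve has no complete description \cite{HO2}.
To our knowledge, it was not known whether the lattice distinguishes any two complex curves of genus at least two, even when their genera differ.

In this paper, we show that the lattice is a complete invariant of these curves.
Throughout, \(k\) and \(k'\) are uncountable algebraically closed fields of characteristic zero.
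A \(k\)-variety \(X\) and a \(k'\)-variety \(X'\) are called \emph{conjugate} if \(X\otimes_{k,\sigma}k'\cong X'\) for some field isomorphism \(\sigma:k\to k'\).

\begin{thm}[Torelli theorem for thick subcategories]\label{thm:main_lattice}
Let \(C\) be a smooth projective curve of genus at least two over \(k\), and let \(X\) be a smooth projective variety over \(k'\).
The partially ordered sets \(\Th(C)\) and \(\Th(X)\) are isomorphic if and only if \(C\) and \(X\) are conjugate.
\end{thm}

For example, if \(k=k'=\mathbb{C}\) and \(C\) is defined over \(\QQ\), then \(X\cong C\) as complex varieties.

\begin{cor}[Classification for complex curves]\label{cor:classification}
Two smooth complex projective curves have isomorphic lattices of thick subcategories if and only if they are conjugate or both have genus one.
\end{cor}

\begin{cor}[Matsui spectra]\label{cor:Matsui}
Let \(C\) and \(X\) be as in Theorem \ref{thm:main_lattice}.
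They are conjugate if and only if there is a bijection \(\tSpec\D(C)\to\tSpec\D(X)\) under which the supports of objects on the two sides correspond.
\end{cor}

We deduce Theorem \ref{thm:main_lattice} from a statement about vector bundles.
Let \(\St(C)\) be the set of isomorphism classes of stable vector bundles on \(C\), of all ranks and degrees.

\begin{thm}[Reconstruction from the vanishing of morphisms]\label{thm:main_stable}
Let \(C\) and \(C'\) be smooth projective curves of genus at least two over \(k\) and \(k'\).
Suppose that there is a bijection \(\varphi:\St(C)\to\St(C')\) such that
\[
\Hom(A,B)=0\iff\Hom(\varphi A,\varphi B)=0\qquad\text{for all }A,B\in\St(C).
\]
Then \(C\) and \(C'\) are conjugate.
\end{thm}

The closest earlier result of this kind is the theorem of Zilber \cite{Zi}.
It recovers a curve from the abstract group of points of its Jacobian, with the curve as a distinguished subset.
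In Theorem \ref{thm:main_stable} no group law is given, and \(\varphi\) is not assumed to preserve ranks.
The main difficulty is to find the Jacobian without knowing which stable bundles are line bundles.

We do this as follows.
Generalized theta divisors define a topology on the stable bundles of a fixed slope, and \(\varphi\) is a homeomorphism for this topology.
If two bundles move over a complete curve and all Ext groups from the first to the second stay zero, then they move only by twists with line bundles.
From this we deduce that \(\varphi\) sends orbits of \(\Pic^0(C)\) to orbits of \(\Pic^0(C')\).
We obtain a Zariski homeomorphism of the Jacobians, to which \cite{KLOS} and the classical Torelli theorem apply.

We do not prove that every isomorphism of lattices is induced by a functor.
We also do not know whether the topology of \(\tSpec\D(C)\), without its distinguished family of supports, determines \(C\).

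\subsection*{Notations and assumptions}
Varieties are irreducible.
Their points are closed points, except in Theorem \ref{thm:KLOS}.
Unless stated otherwise, \(C\) is a smooth projective curve of genus \(g\ge2\) over \(k\).
We put \(h=g-1\) and \(J=\Pic^0(C)\), and we use \(g',h',J'\) for a second curve \(C'\).

The thick subcategory generated by a collection of objects is denoted by \(\ang{-}\), and \(\Hom^*\) is the sum of all Ext groups.
A bundle is a vector bundle.
For a nonzero bundle \(E\), we write \(\mu(E)\) for its slope, and \(\mu_-(E)\le\mu_+(E)\) for its smallest and largest Harder--Narasimhan slopes.
The Riemann--Roch formula reads
\begin{equation}\label{eq:RR}
\chi(E,F)=\rk E\cdot\rk F\cdot(\mu(F)-\mu(E)-h).
\end{equation}
The Jordan--H\"older factors of a semistable bundle are called its stable factors.
The set of stable bundles of slope \(\mu\) is denoted by \(\St_\mu(C)\).
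The \emph{orbit} of a stable bundle \(A\) is \(J\cdot A=\{A\otimes N\mid N\in J\}\).
Taking determinants shows that the stabilizer of \(A\) is contained in the finite group \(J[\rk A]\).
We call \(A\) \emph{free} if its stabilizer is trivial.

\section{Preliminaries}

We first list the facts on vector bundles that we use.

\begin{thm}\label{thm:bundles}
Let \(r\ge1\) and \(d\) be integers.
\begin{enumerate}
\item (\cite{LP}) The stack of bundles of rank \(r\) and degree \(d\) on \(C\) is irreducible, and the stable bundles form a nonempty open substack.
\item (\cite{LP}) The S-equivalence classes \([E]\) of semistable bundles of rank \(r\) and degree \(d\) are the points of a projective variety \(M(r,d)\) of dimension \(r^2h+1\).
It is a good quotient of an open subscheme of a Quot scheme.
\item (Langton, \cite{La}) A family of semistable bundles over a dense open subset of a smooth projective curve \(T\) extends to a family of semistable bundles over \(T\).
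\item (Faltings, \cite{Fa}) For every semistable bundle \(E\), there is a nonzero bundle \(F\) such that \(H^*(C,E\otimes F)=0\).
\item (Raynaud, \cite{Ray}) Let \(W\) be a bundle of slope \(h\).
If \(\{N\in J\mid H^0(W\otimes N)\ne0\}\) is not all of \(J\), then it is the support of an effective divisor of class \(\rk W\cdot\theta\), where \(\theta\) is the principal polarization.
\end{enumerate}
\end{thm}

For a subvariety \(Z\subset M(r,d)\), we write \(Z^s\) for its open set of stable points.
By (2) and (3), every irreducible closed curve in a product of spaces \(M(r_i,d_i)\) is the image of a smooth projective curve carrying a family of semistable bundles for each factor.

\begin{lem}\label{lem:acyclic}
Let \(G\) be a nonzero coherent sheaf and \(A\) a nonzero bundle with \(\Hom^*(G,A)=0\).
Then \(G\) and \(A\) are semistable bundles, and \(\mu(A)=\mu(G)+h\).
Moreover, \(\Hom^*(G_1,A_1)=0\) for all stable factors \(G_1\) of \(G\) and \(A_1\) of \(A\).
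\end{lem}
\begin{proof}
Every subsheaf \(G'\subset G\) satisfies \(\Ext^1(G',A)=0\), so \(G\) has no torsion.
By \eqref{eq:RR}, we have \(\mu(A)=\mu(G)+h\) and \(\mu(G')\le\mu(G)\) for \(G'\neq0\).
If \(\mu(G')=\mu(G)\), then \(\Hom^*(G',A)=0\).
In the same way, a nonzero subsheaf \(A'\subset A\) satisfies \(\Hom(G,A')=0\).
Hence \(\mu(A')\le\mu(A)\), and equality implies \(\Hom^*(G,A')=0\).
The last assertion follows by induction on the ranks.
\end{proof}

\begin{lem}\label{lem:generic}
Let \(E,F\) be bundles and \(\mu\in\QQ\) with \(\mu_+(F)-h\le\mu\le\mu_-(E)+h\).
A zero bundle imposes no condition here.
Then there is a stable bundle \(G\) of slope \(\mu\) with \(\Hom(E,G)=\Hom(G,F)=0\).
\end{lem}
\begin{proof}
Let \(E_j\) be a Harder--Narasimhan factor of \(E\).
By Theorem \ref{thm:bundles} (4), there is a bundle \(G_0\) of slope \(\mu(E_j)+h\ge\mu\) with \(\Hom(E_j,G_0)=0\).
For sufficiently divisible \(n\), the bundle \(G_0^{\oplus n}\) has a subsheaf of full rank and slope \(\mu\).
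Thus \(\Hom(E_j,G)=0\) is a nonempty open condition on bundles \(G\) of slope \(\mu\) and sufficiently divisible rank.
The dual statement holds for the factors of \(F\).
Now apply Theorem \ref{thm:bundles} (1).
\end{proof}

\begin{lem}\label{lem:closed}
Suppose that \((z_1,z_2)\in M(r_1,d_1)\times M(r_2,d_2)\) lies in the Zariski closure of a set of pairs \((A,B)\) of stable bundles with \(\Hom(A,B)\ne0\).
Then some stable factor of \(z_1\) has a nonzero morphism to some stable factor of \(z_2\).
\end{lem}
\begin{proof}
The condition \(\Hom\ne0\) defines a closed invariant subset of the product of the two parameter schemes in Theorem \ref{thm:bundles} (2).
Its image in the good quotient is closed.
Hence there is a nonzero morphism between some representatives of \(z_1\) and \(z_2\), and therefore between two of their stable factors.
\end{proof}

Next we recall the thick subcategories on a curve.
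A full subcategory of \(\mathrm{Coh}(C)\) is \emph{wide} if it is closed under kernels, cokernels and extensions.
Every object of \(\D(C)\) is the sum of its shifted cohomology sheaves, and intersection with \(\mathrm{Coh}(C)\) identifies \(\Th(C)\) with the lattice of wide subcategories \cite{Br}.
We use this identification from now on.

A \emph{brick} is a coherent sheaf whose only endomorphisms are scalars.
It is either a skyscraper sheaf \(k(x)\) or a bundle.
Let \(\mathcal S\) be a set of bricks with no nonzero morphisms between distinct members.
The category \(\Filt(\mathcal S)\) of their iterated extensions is wide, and its simple objects are the members of \(\mathcal S\) \cite{Rin}.
The following is essentially contained in \cite{EL}.

\begin{prop}\label{prop:thick}
\begin{enumerate}
\item A proper wide subcategory either consists of the torsion sheaves supported in some set of points, or consists of bundles.
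In both cases its objects have finite length.
\item The map \(B\mapsto\ang{B}\) is a bijection from isomorphism classes of bricks to the atoms, that is, the minimal nonzero elements, of \(\Th(C)\).
\item If nonzero bundles \(A,B\) lie in a proper wide subcategory, then \(\mu_+(B)-\mu_-(A)\le h\).
\end{enumerate}
\end{prop}
\begin{proof}
(1) A wide subcategory containing a sheaf with torsion at \(x\) contains \(k(x)\).
If it also contains a sheaf of positive rank, then it contains a nonzero bundle \(E\), and hence \(E(nx)\) for every \(n\).
Every coherent sheaf is a cokernel of a morphism between sums of these bundles.
This gives the dichotomy.
In a wide subcategory consisting of bundles, the length of an object is bounded by its rank.

(2) Every nonzero wide subcategory contains a brick, by (1).
A nonzero object of \(\Filt(B)\) has \(B\) both as a quotient and as a subobject, so \(B\) is the only brick in \(\Filt(B)\).

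(3) We may assume that \(A\) and \(B\) are simple objects of the subcategory.
If the inequality fails, then \eqref{eq:RR} gives a nonzero morphism \(A\to B\) which factors through the last Harder--Narasimhan quotient of \(A\).
It is an isomorphism because \(A\) and \(B\) are simple.
Thus \(A\cong B\) is semistable, and \(\mu_+(B)-\mu_-(A)=0\), a contradiction.
\end{proof}

\begin{example}[see \cite{EL,HO}]\label{ex:low_genus}
\begin{enumerate}
\item On \(\mathbb P^1\), a nonzero proper thick subcategory is generated either by a set of skyscraper sheaves or by one line bundle \(\cO(n)\).
\item On an elliptic curve, the nonzero proper thick subcategories correspond to pairs consisting of a slope \(\mu\in\QQ\cup\{\infty\}\) and a nonempty set of stable sheaves of slope \(\mu\).
The order is inclusion of these sets.
For each \(\mu\), the stable sheaves are in bijection with the points of the curve.
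\end{enumerate}
In both cases the lattice depends only on the genus and the cardinality of the base field.
\end{example}

Finally, we state the case of the topological reconstruction theorem that we need.

\begin{thm}[Koll\'ar--Lieblich--Olsson--Sawin, \cite{KLOS}]\label{thm:KLOS}
Let \(Y\) and \(Y'\) be normal projective varieties of dimension at least two over \(k\) and \(k'\).
Every homeomorphism between their Zariski topological spaces is induced by a field isomorphism \(\sigma:k\to k'\) and an isomorphism \(Y\otimes_{k,\sigma}k'\to Y'\) of \(k'\)-varieties.
\end{thm}

\section{Theta divisors, the theta topology, and complete families}

For \(H\in\St_{\mu-h}(C)\), put
\[
\Theta_H=\{A\in\St_\mu(C)\mid\Hom(H,A)\ne0\}.
\]
By \eqref{eq:RR}, the condition is equivalent to \(\Hom^*(H,A)\neq0\).

\begin{defn}
The \emph{theta topology} on \(\St_\mu(C)\) is the coarsest topology in which all the sets \(\Theta_H\) are closed.
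\end{defn}

Thus we treat \(A\) as a point at which an object \(H\) is supported when \(\Hom^*(H,A)\ne0\), as is done for the prime objects of \cite{Mk2}.
Topological statements about subsets of \(\St_\mu(C)\) refer to this topology.
A family of stable bundles over a variety \(Z\) gives a continuous map \(Z\to\St_\mu(C)\).
The inclusion \(M(r,d)^s\to\St_{d/r}(C)\) is continuous by Lemma \ref{lem:closed}.

Theta functions are known to separate points of the moduli spaces \cite{Es,AK}.
We need a separation statement that applies to all ranks at once.

\begin{prop}\label{prop:separation}
Let \(A_1,\dots,A_s\in\St_\mu(C)\) be distinct, with \(s\ge1\), and put \(A=\bigoplus_i A_i\).
Let \(E\) be a bundle with \(\Hom(E,A)=0\).
Then there are \(H_1,\dots,H_n\in\St_{\mu-h}(C)\) with the following properties.
\begin{enumerate}
\item \(\Hom(H_j,A)=0\) for all \(j\).
\item If \(B\) is semistable of slope \(\mu\) and \(\Hom(E,B)\ne0\), then \(\Hom(H_j,B)\ne0\) for some \(j\).
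\end{enumerate}
\end{prop}
\begin{proof}
By Theorem \ref{thm:bundles} (4), there is a nonzero bundle \(H_0\) with \(\Hom^*(H_0,A)=0\).
Let \(\cQ=\D(C)/\ang{H_0}\) be the Verdier quotient.
If \(\Hom^*(H_0,B)=0\), then morphisms to shifts of \(B\) are the same in \(\cQ\) as in \(\D(C)\).
In particular, \(F_i=\Hom(-,A_i)\) is a functor on \(\cQ\).

Choose an exact sequence \(0\to P_1\to P_0\to E\to0\) of bundles with \(\Ext^1(P_0,A)=0\) and \(a=\chi(P_0,A)>0\).
The maps \(F_i(P_0)\to F_i(P_1)\) are injective.
Let \(L\) be a line bundle of very negative degree, and put \(m=\chi(L,A)\) and \(P=L^{\oplus a}\).
Since the \(A_i\) have the same slope, \eqref{eq:RR} gives \(\dim F_i(P)=\dim F_i(P_0^{\oplus m})\) for every \(i\).
By Lemma \ref{lem:density} below, there is a morphism \(P\to P_1^{\oplus m}\) in \(\cQ\) such that the composite
\[
\gamma:P\to P_1^{\oplus m}\to P_0^{\oplus m}
\]
becomes an isomorphism under every \(F_i\).

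Let \(H\in\D(C)\) be a cone of \(\gamma\) in \(\cQ\).
Since \(\Ext^1(P,A)=\Ext^1(P_0,A)=0\), we have \(\Hom^*(H,A)=0\).
Let \(B\) be as in (2), and suppose that \(\Hom^*(H_0,B)=0\).
The kernel of \(\Hom(\gamma,B)\) contains \(\Hom(E,B)^{\oplus m}\), so \(\Hom(H,B)\ne0\).
In every case, therefore, \(\Hom^*(H_0\oplus H,B)\ne0\).
By Lemma \ref{lem:acyclic}, we can take for \(H_1,\dots,H_n\) the stable factors of the cohomology sheaves of \(H_0\oplus H\).
\end{proof}

The next lemma is an analogue of the Jacobson density theorem.

\begin{lem}\label{lem:density}
Keep the notation \(H_0,\cQ,F_i\) above, and let \(P_1\) be a bundle.
There is a constant \(c\) such that, for every bundle \(P\) with \(\mu_+(P)\le c\), the map
\[
\Hom_\cQ(P,P_1)\to\prod_i\Hom_k(F_i(P_1),F_i(P))
\]
is surjective.
\end{lem}
\begin{proof}
Let \(f:P_1\to\widetilde A=\bigoplus_iA_i\otimes F_i(P_1)^*\) be the canonical morphism.
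The target of our map is \(\Hom(P,\widetilde A)\), and the map is composition with \(f\).
Denote its image by \(F'(P)\).
Then \(F'\) is a subfunctor of \(\Hom(-,\widetilde A)\) with respect to all morphisms in \(\cQ\).

Let \(A'\subset\widetilde A\) be the sum of the images of all elements of \(F'(P)\), as \(P\) ranges over all bundles.
Since \(\widetilde A\) is noetherian and \(F'\) is additive, \(A'\) is the image of a single element \(f_2\in F'(P_2)\).
Choose \(c\) so that \(\Ext^1(P,\ker f_2)=\Ext^1(P,A')=0\) whenever \(\mu_+(P)\le c\).
For such \(P\), every morphism \(P\to A'\) factors through \(f_2\).
Hence \(F'(P)=\Hom(P,A')\).

Take an exact sequence \(0\to P'\to P''\to H_0\to0\) of bundles with \(\mu_+(P'')\le c\).
Then \(\mu_+(P')\le c\) as well.
The morphism \(P'\to P''\) is invertible in \(\cQ\), so \(\Hom(P'',A')\to\Hom(P',A')\) is bijective.
Thus \(\Hom^*(H_0,A')=0\), and \(A'\) is zero or has slope \(\mu\).
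As \(\widetilde A\) is polystable, \(A'=\bigoplus_i A_i\otimes V_i\) for subspaces \(V_i\subset F_i(P_1)^*\).
Since \(A'\) contains the image of \(f\), each \(V_i\) is the whole space.
\end{proof}

\begin{prop}\label{prop:family}
Let \(\cU=(U_z)\) be a family of semistable bundles of slope \(\mu\) over a projective scheme \(Z\).
Let \(A_1,\dots,A_s\in\St_\mu(C)\), \(s\ge1\), satisfy \(\Hom(U_z,A_i)=0\) for all \(z\) and \(i\).
Then the stable members of the family are covered by finitely many sets \(\Theta_H\), none of which contains any \(A_i\).
\end{prop}
\begin{proof}
Let \(p,q\) be the projections of \(Z\times C\) to \(Z\) and \(C\), and put \(A=\bigoplus_i A_i\).
Write \((n)\) for the twist by the \(n\)-th power of an ample line bundle on \(Z\).
For \(n\gg0\), the sheaf \(E=q_*\cU(n)\) is a bundle, the higher direct images vanish, and \(E\) surjects onto every \(U_z\).

Put \(\cW=\cU\otimes q^*(A^*\otimes\omega_C)\).
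The hypothesis and Serre duality give \(R^1p_*\cW=0\).
Therefore
\[
\Hom(E,A)^*=H^1(Z\times C,\cW(n))=H^1(Z,(p_*\cW)(n))=0
\]
for \(n\gg0\).
Apply Proposition \ref{prop:separation} to \(E\).
\end{proof}

\begin{cor}\label{cor:orbit}
Let \(E\in\St_\mu(C)\).
\begin{enumerate}
\item The map \(J\to\St_\mu(C)\), \(N\mapsto E\otimes N\), is continuous and closed.
If \(E\) is free, it is a homeomorphism onto \(J\cdot E\).
\item Let \(S\subset J\cdot E\) be closed and irreducible, and let \(A_1,\dots,A_s\in\St_\mu(C)\setminus S\), \(s\ge1\).
Then some \(\Theta_H\) contains \(S\) and none of the \(A_i\).
\end{enumerate}
\end{cor}
\begin{proof}
Apply Proposition \ref{prop:family} to the family \((E\otimes N)\) over closed subsets of \(J\).
In (2), one of the finitely many sets \(\Theta_H\) contains \(S\), because \(S\) is irreducible.
\end{proof}

The closure of a curve of stable bundles may contain bundles of smaller rank.
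The next proposition restricts them.
Its proof uses Langton's elementary modifications, and is parallel to Ribet's lemma on lattices in representations \cite{Rib}.

\begin{prop}\label{prop:curve_closure}
Let \(\Gamma\subset M(r,d)\) be an irreducible closed curve with \(\Gamma^s\ne\emptyset\).
If a stable bundle \(A\) lies in the closure of \(\Gamma^s\) in the theta topology, then \(\Gamma\) contains a point of the form \([A^{\oplus n}]\).
\end{prop}
\begin{proof}
Suppose that \(\Gamma\) contains no such point.
Choose a family \(\cU\) of semistable bundles over a smooth projective curve \(T\) mapping onto \(\Gamma\).
Only finitely many fibres are not stable, and no stable fibre is isomorphic to \(A\).
Thus \(\Hom(U_t,A)\ne0\) for only finitely many \(t\).
We will modify \(\cU\) at each such \(t\) so that this group vanishes.
Proposition \ref{prop:family} then shows that \(A\) is not in the closure of \(\Gamma^s\).

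Fix such a point \(t\), and put \(\cU^0=\cU\).
Given \(\cU^n\), let \(Q^n\) be the largest quotient of its fibre \(U^n_t\) that lies in \(\Filt(A)\), and let \(K^n\) be the kernel.
Then \(\Hom(K^n,A)=0\).
Define \(\cU^{n+1}=\ker(\cU^n\to Q^n)\).
There is an exact sequence
\[
0\to Q^n\to U^{n+1}_t\to K^n\to0.
\]
Hence all the \(U^n_t\) are semistable and S-equivalent, and our assumption gives \(K^n\ne0\).
The composite \(Q^n\to U_t^{n+1}\to Q^{n+1}\) is surjective, because its cokernel is a quotient of \(K^n\) in \(\Filt(A)\).

If some \(Q^n\) is zero, we are done.
Otherwise we may renumber so that all the maps \(Q^n\to Q^{n+1}\) are isomorphisms.
The maps \(K^{n+1}\to K^n\) are then isomorphisms too.
It follows that \(\cU^0/\cU^n\) has fibre \(Q^0\) at \(t\) and has a filtration with \(n\) factors isomorphic to \(Q^0\).
It is therefore flat over \(\cO_{T,t}/\mathfrak m_t^n\), as in the proof of \cite[Theorem 2.B.1]{HL}.

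Consider the relative Quot scheme of quotients of \(\cU^0\) with the rank and degree of \(Q^0\).
It is proper over \(T\) and has a section over every infinitesimal neighbourhood of \(t\), so it surjects onto \(T\).
Since \(0<\rk Q^0<r\) and \(\mu(Q^0)=d/r\), this contradicts the stability of the general fibre.
\end{proof}

The last result of this section is the means by which we will recognize orbits.
The inequality \(\Delta\ge0\) in its proof is the relative Bogomolov inequality; see \cite{Fa,Mo}.

\begin{prop}\label{prop:rigidity}
Let \(\cU\) and \(\cV\) be families of semistable bundles over a smooth projective curve \(T\), with \(\Hom^*(U_t,V_t)=0\) for every \(t\in T\).
Then all stable members of \(\cU\) lie in one orbit.
\end{prop}
\begin{proof}
For a bundle \(\cW\) of rank \(w\) on \(T\times C\), put
\[
\Delta(\cW)=\frac{c_1(\cW)^2}{2w^2}-\frac{\mathrm{ch}_2(\cW)}{w},
\qquad
\xi(\cW)=\frac{c_1(\cW)}{w}-\frac{K_C}{2}.
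\]
The number \(\Delta\) is additive under tensor products and invariant under duality.
It vanishes on line bundles and on bundles pulled back from \(C\).

Let \(p:T\times C\to T\) be the projection, and suppose that some fibre \(W_t\) has no cohomology.
Then \(p_*\cW=0\), and \(\xi(\cW)\) has degree zero on \(\{t\}\times C\).
The Hodge index theorem gives \(\xi(\cW)^2\le0\), and Riemann--Roch on \(T\times C\) gives
\begin{equation}\label{eq:length}
\operatorname{length}R^1p_*\cW=-\chi(\cW)=w\Bigl(\Delta(\cW)-\tfrac12\xi(\cW)^2\Bigr).
\end{equation}

We claim that every family \(\cU\) of semistable bundles satisfies \(\Delta(\cU)\ge0\), and that its stable members lie in one orbit if equality holds.
To prove the claim, we may replace \(T\) by a finite cover and twist by a family of line bundles of degree zero.
We may thus assume that \(\det U_t\) does not depend on \(t\).
Let \(H\) be a nonzero bundle with \(\Hom^*(H,U_t)=0\) for some \(t\); one exists by Theorem \ref{thm:bundles} (4).
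Then \(\xi(H^*\otimes\cU)\) is numerically a multiple of \(\{t\}\times C\), so \eqref{eq:length} becomes
\[
\operatorname{length}R^1p_*(H^*\otimes\cU)=\rk H\cdot\rk\cU\cdot\Delta(\cU).
\]
Hence \(\Delta(\cU)\ge0\).
If \(\Delta(\cU)=0\), then every such \(H\) satisfies \(\Hom^*(H,U_s)=0\) for all \(s\in T\).
Proposition \ref{prop:separation}, applied with \(A=U_t\) and \(E=U_s\), now shows that any two stable fibres are isomorphic.
This proves the claim.

For the given families, \eqref{eq:length} applied to \(\cU^*\otimes\cV\) gives \(\Delta(\cU)+\Delta(\cV)\le0\).
By the claim, \(\Delta(\cU)=0\), and the assertion follows.
\end{proof}

\section{Slopes and stability in the lattice}

Call an atom \(a\) of a lattice \emph{pointlike} if there is an atom \(b\ne a\) such that \(a\) and \(b\) are the only atoms below \(a\vee b\).

\begin{lem}\label{lem:pointlike}
The pointlike atoms of \(\Th(C)\) are exactly the subcategories \(\ang{k(x)}\).
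\end{lem}
\begin{proof}
These atoms are pointlike by Proposition \ref{prop:thick}.
Let \(A\) be a brick of positive rank, and let \(B\) be another brick.
If \(\ang{A,B}\) is the whole category, it contains infinitely many bricks.
Otherwise it consists of bundles and has at least two simple objects \(S_1,S_2\).
By \eqref{eq:RR}, we have \(\chi(S_1,S_2)+\chi(S_2,S_1)<0\).
So there is a nonsplit extension of one by the other, and this extension is a third brick.
\end{proof}

For the rest of this section, bricks have positive rank.
We write \(A\sim B\) if \(\ang{A,B}\ne\D(C)\).
We write \(A\sim_nB\) if there are bricks \(E_i\) with \(A=E_0\sim E_1\sim\dots\sim E_n=B\).
Put \(I(A)=[\mu_-(A),\mu_+(A)]\cap\QQ\).

\begin{lem}\label{lem:distance}
For \(n\ge2\), we have \(A\sim_nB\) if and only if
\[
\mu_+(B)-\mu_-(A)\le nh\quad\text{and}\quad\mu_+(A)-\mu_-(B)\le nh.
\]
\end{lem}
\begin{proof}
The inequalities are necessary by Proposition \ref{prop:thick} (3).
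By the same result, the interval \(K(A)=[\mu_+(A)-h,\mu_-(A)+h]\) is nonempty.
The inequalities say that the distance between \(K(A)\) and \(K(B)\) is at most \((n-2)h\).
So we can choose rational numbers \(\nu_1,\dots,\nu_{n-1}\) with \(\nu_1\in K(A)\), \(\nu_{n-1}\in K(B)\) and \(|\nu_{i+1}-\nu_i|\le h\).
By Lemma \ref{lem:generic}, we can successively choose stable bundles \(E_i\) of slope \(\nu_i\) so that consecutive members of \(A,E_1,\dots,E_{n-1},B\) have no nonzero morphism in either direction.
Two such bricks generate a wide subcategory consisting of bundles.
\end{proof}

\begin{lem}\label{lem:hom_lattice}
Let \(A,B\) be semistable bricks with \(\mu(A)<\mu(B)\).
Then \(\Hom(A,B)=0\) if and only if \(A\sim B\) and \(I(E)\subset[\mu(A),\mu(B)]\) for every brick \(E\in\ang{A,B}\).
\end{lem}
\begin{proof}
We always have \(\Hom(B,A)=0\).
If also \(\Hom(A,B)=0\), then \(\ang{A,B}=\Filt(A,B)\), and the condition holds.
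Conversely, suppose that it holds.
The simple objects of \(\ang{A,B}\) then have slopes in \([\mu(A),\mu(B)]\).
Hence the composition factors of \(A\) in this category all have slope \(\mu(A)\), and those of \(B\) all have slope \(\mu(B)\).
There is no common factor, so \(\Hom(A,B)=0\).
\end{proof}

\begin{prop}\label{prop:lattice_to_stable}
Let \(C,C'\) be curves of genus at least two with \(\Th(C)\cong\Th(C')\).
Then there is a bijection \(\St(C)\to\St(C')\) as in Theorem \ref{thm:main_stable}.
\end{prop}
\begin{proof}
By Lemma \ref{lem:pointlike}, the isomorphism induces a bijection \(\varphi\) between the bricks of positive rank.
It preserves the relations \(\sim_n\).
By Lemma \ref{lem:distance} and the existence of stable bundles of every slope,
\[
I(B)\subset I(A)\iff\{E\mid E\sim_2A\}\subset\{E\mid E\sim_2B\}.
\]
Thus \(\varphi\) preserves inclusions between the sets \(I(A)\).
The minimal ones are the single points.
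Hence \(\varphi\) and its inverse preserve semistability, and there is a bijection \(\alpha:\QQ\to\QQ\) such that \(I(\varphi A)=\alpha(I(A))\) for every brick \(A\).

By Lemma \ref{lem:distance}, for \(n\ge2\) the map \(\alpha\) sends the closed ball of radius \(nh\) about \(\mu\) onto the closed ball of radius \(nh'\) about \(\alpha(\mu)\).
A number \(y\) lies between \(x\) and \(z\) if and only if, for all large radii, the ball about \(y\) contains the intersection of the balls about \(x\) and \(z\).
So \(\alpha\) is monotone.
Duality induces an automorphism of \(\Th(C')\) which reverses slopes.
After composing with it if necessary, we may assume that \(\alpha\) is increasing.
Lemma \ref{lem:hom_lattice} then shows that \(\Hom(A,B)=0\) is equivalent to \(\Hom(\varphi A,\varphi B)=0\), for semistable bricks with \(\mu(A)<\mu(B)\).

For a semistable brick \(A\), let \(\mathcal N(A)\) be the set of semistable bricks \(H\) of slope less than \(\mu(A)\) such that \(\Hom(H,A)=0\) and \(\mu(H)\) is as small as possible.
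By \eqref{eq:RR} and Lemma \ref{lem:generic}, this smallest slope is \(\mu(A)-h\).
We have \(\varphi(\mathcal N(A))=\mathcal N(\varphi A)\).
For \(A,B\) of the same slope, Lemma \ref{lem:acyclic} and Proposition \ref{prop:separation} show that \(\mathcal N(A)\subset\mathcal N(B)\) if and only if every stable factor of \(B\) is a stable factor of \(A\).
A semistable brick whose stable factors are all isomorphic is stable.
Hence the stable bundles of a given slope are exactly the semistable bricks of that slope for which \(\mathcal N(A)\) is maximal.

So \(\varphi\) restricts to a bijection \(\St(C)\to\St(C')\).
For stable bundles with \(\mu(A)\ge\mu(B)\), we have \(\Hom(A,B)\ne0\) only when \(A\cong B\).
The required equivalence therefore holds for all pairs.
\end{proof}

\section{Neighbouring bundles}

In this section we express the relation ``being twisted by the same line bundle'' through nonzero morphisms between stable bundles.

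\begin{defn}
Let \(A,G\) be stable bundles with \(\mu(A)<\mu(G)\).
We say that they are \emph{neighbours} of each other if \(\Hom(A\otimes N,G)=0\) for all \(N\in J\), and there is an exact sequence \(0\to A\to F\to G\to0\) with \(F\) stable.
\end{defn}

For such a sequence and \(N\in J\), the long exact sequences give
\begin{equation}\label{eq:link}
\Hom(A\otimes N,F)\ne0\iff A\otimes N\cong A,
\qquad
\Hom(F,G\otimes N)\ne0\iff G\otimes N\cong G.
\end{equation}

\begin{lem}\label{lem:neighbour}
\begin{enumerate}
\item A general stable bundle of any given rank and degree is free.
\item Let \(A\) be stable of slope \(d_0/r_0\), written in lowest terms.
Let \(r,d\) satisfy \(r_0d-d_0r=\pm1\), \(r>\rk A\) and \(r\ge3\).
Then a general stable bundle of rank \(r\) and degree \(d\) is a neighbour of \(A\).
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let the rank be \(r\), and let \(N\in J[r]\) be nontrivial.
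Take a sum \(G_0\) of \(r\) general line bundles whose degrees differ by at most one and have the prescribed sum.
Since \(h\ge1\), we have \(\Hom(G_0,G_0\otimes N)=0\).
This is an open condition and \(J[r]\) is finite, so Theorem \ref{thm:bundles} (1) applies.

(2) By duality, we may assume that the sign is positive.
Put \(\delta(E)=r_0\deg E-d_0\rk E\).
Every subsheaf of \(A\) other than \(0\) and \(A\) has \(\delta\le-1\).
A sheaf of positive rank with \(\delta=1\) is a stable bundle if and only if all its proper subsheaves have \(\delta\le0\).

Let \(G\) be stable of rank \(r\) and degree \(d\).
By \eqref{eq:RR}, there is a nonsplit extension \(0\to A\to F\to G\to0\).
We check that \(F\) is stable by a classical argument; compare \cite{Ram}.
A subsheaf \(F'\subset F\) with \(\delta(F')\ge1\) must surject onto \(G\) and meet \(A\) in \(0\) or \(A\).
The first case would split the sequence, so \(F'=F\).

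Now suppose that there is a nonzero morphism \(A\otimes N\to G\).
Its image is a proper subsheaf of \(G\), so it has \(\delta\le0\).
The kernel then has \(\delta\ge0\), and hence is zero.
The cokernel \(Q\) has \(\delta=1\), and all its proper subsheaves have \(\delta\le0\).
Thus \(Q\) is a stable bundle.
Put \(a=\rk A\) and \(q=r-a\).
We have \(\Hom(Q,A\otimes N)=0\), so \(\dim\Ext^1(Q,A\otimes N)=aqh+a/r_0\).
As \(N\), \(Q\) and the extension class vary, the bundles \(G\) of this form depend on at most
\[
g+(q^2h+1)+(aqh+a/r_0-1)
\]
parameters.
The difference between \(r^2h+1\) and this number is
\[
h(ar-1)-a/r_0\ \ge\ a(r-1)-1\ >\ 0.
\]
Hence a general \(G\) satisfies \(\Hom(A\otimes N,G)=0\) for all \(N\).
\end{proof}

\begin{prop}\label{prop:chain}
Let \(A,B\in\St(C)\).
There are stable bundles \(E_0=A,E_1,\dots,E_m=B\) and a set \(\Omega\) of ordered pairs of indices with the following property.
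For bundles \(E_i'\in J\cdot E_i\), the following are equivalent.
\begin{enumerate}
\item \(\Hom(E_i',E_j')\ne0\) for all \((i,j)\in\Omega\).
\item There is \(N\in J\) such that \(E_i'\cong E_i\otimes N\) for all \(i\).
\end{enumerate}
\end{prop}
\begin{proof}
Consider the graph whose vertices are the free stable bundles, with neighbours joined by an edge.
By Lemma \ref{lem:neighbour}, any finite set of stable bundles of the same slope has a common free neighbour.
So all vertices of a given slope lie in one component.

Let \(d_0/r_0\) and \(d/r\) be fractions with \(r_0d-d_0r=\pm1\), \(r>r_0\ge1\) and \(r\ge3\).
Lemma \ref{lem:neighbour}, applied to a free bundle of rank \(r_0\) and degree \(d_0\), shows that these two slopes give the same component.
Every fraction with denominator at least three is related in this way to a fraction with smaller denominator.
For each integer \(n\), the consecutive members of
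\[
n,\quad n+\tfrac13,\quad n+\tfrac12,\quad n+\tfrac23,\quad n+1
\]
are related as well.
Thus the graph is connected.

It follows that \(A\) and \(B\) are joined by a chain of neighbours whose interior members are free.
Between each pair of consecutive members, insert a stable extension \(F\) as in the definition.
Let \(\Omega\) consist of the pairs given by all the inclusions into, and surjections from, these extensions.
Clearly (2) implies (1).
Assume (1).
By \eqref{eq:link}, the three terms of each extension are twisted by a common line bundle.
Two consecutive extensions share a free term, so these line bundles coincide.
\end{proof}

\section{Proof of Theorem \ref{thm:main_stable}}

Let \(\varphi:\St(C)\to\St(C')\) be as in the theorem.

\begin{lem}\label{lem:alpha}
There is an increasing bijection \(\alpha:\QQ\to\QQ\) such that \(\mu(\varphi A)=\alpha(\mu(A))\) and \(\alpha(\mu+h)=\alpha(\mu)+h'\).
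For each \(\mu\), the map \(\varphi:\St_\mu(C)\to\St_{\alpha(\mu)}(C')\) is a homeomorphism with \(\varphi(\Theta_H)=\Theta_{\varphi H}\).
\end{lem}
\begin{proof}
Let \(n\ge2\).
There are stable bundles \(A=E_0,\dots,E_n=B\) with \(\Hom(E_i,E_{i+1})=0\) for all \(i\) if and only if \(\mu(B)\le\mu(A)+nh\).
Indeed, the inequality is necessary by \eqref{eq:RR}.
If it holds, Lemma \ref{lem:generic} provides \(E_i\) of slope \(\mu(A)+ih\) for \(0<i<n\).

So \(\varphi\) identifies the relation \(\mu(B)\le\mu(A)+nh\) with the corresponding relation on \(C'\).
For fixed \(n\), the sets \(\{B\mid\mu(B)\le\mu(A)+nh\}\) are ordered by inclusion according to \(\mu(A)\).
This gives \(\alpha\), and shows that \(\alpha(\mu+nh)=\alpha(\mu)+nh'\).
Comparing \(n=2\) and \(n=3\) gives the same formula for \(n=1\).
The last assertion follows.
\end{proof}

We next show that the image of an orbit can degenerate only in a restricted way.

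\begin{lem}\label{lem:boundary}
Let \(O\subset\St(C)\) be an orbit.
Let \(Z\) be an irreducible closed subvariety of a moduli space \(M(r,d)\) of bundles on \(C'\), and suppose that \(Z^s\) is a dense subset of \(\varphi(O)\).
Then every point of \(Z\) has the form \([A^{\oplus n}]\) with \(A\in\varphi(O)\).
\end{lem}
\begin{proof}
We first show that \(\dim Z\ge2\).
By Corollary \ref{cor:orbit}, points are closed in the theta topology, and \(\varphi(O)\) is closed.
Since \(g\ge2\), a curve in \(J\) gives an infinite proper closed subset of \(\varphi(O)\).
In particular, \(Z\) is not a point.
If \(Z\) were a curve, then \(\varphi(O)\setminus Z^s\) would be finite by Proposition \ref{prop:curve_closure}.
Every infinite closed subset of \(\varphi(O)\) would then contain \(Z^s\), and so equal \(\varphi(O)\).
This is a contradiction.

Let \(z\in Z\), and let \(A_1,\dots,A_s\) be its distinct stable factors.
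Since \(\dim Z\ge2\), there is an irreducible closed curve \(\Gamma\subset Z\) through \(z\) which meets \(Z^s\) and contains no point of the form \([A_i^{\oplus n}]\), except possibly \(z\).
For instance, take a component through \(z\) of a general complete intersection curve through \(z\).
Let \(S\subset\varphi(O)\) be the closure of \(\Gamma^s\) in the theta topology.
It is irreducible.

Suppose that no \(A_i\) lies in \(S\).
Apply Corollary \ref{cor:orbit} (2) to \(\varphi^{-1}(S)\), and transport the result by \(\varphi\).
We obtain a stable bundle \(H\) on \(C'\) such that \(\Theta_H\) contains \(\Gamma^s\) and none of the \(A_i\).
This contradicts Lemma \ref{lem:closed}, since \(z\) lies in the Zariski closure of \(\Gamma^s\).
Hence some \(A_i\) lies in \(S\).
By Proposition \ref{prop:curve_closure}, \(\Gamma\) contains a point \([A_i^{\oplus n}]\), and this point must be \(z\).
\end{proof}

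\begin{prop}\label{prop:orbits}
For every \(A\in\St(C)\), we have \(\varphi(J\cdot A)=J'\cdot\varphi A\).
\end{prop}
\begin{proof}
By symmetry, it suffices to show that \(\varphi(J\cdot A)\) is contained in an orbit.
By Lemma \ref{lem:generic}, there is a stable bundle \(B\) of slope \(\mu(A)+h\) with \(\Hom(A,B)=0\).
Take \(E_0=A,\dots,E_m=B\) and \(\Omega\) as in Proposition \ref{prop:chain}.
For \(N\in J\), put
\[
\Phi(N)=\bigl(\varphi(E_0\otimes N),\dots,\varphi(E_m\otimes N)\bigr).
\]
The ranks and degrees of these bundles take countably many values.
Since \(k\) is uncountable, they are constant on some Zariski dense subset \(J_0\subset J\).
Thus \(\Phi(J_0)\) lies in a product \(M_0\times\dots\times M_m\) of moduli spaces of bundles on \(C'\).
Replace \(J_0\) by a dense subset for which the Zariski closure \(R\) of \(\Phi(J_0)\) is minimal.
Then \(R\) is irreducible, because \(J\) is irreducible.

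Let \(Z_i\subset M_i\) be the image of \(R\).
The intersection of \(\varphi(J\cdot E_i)\) with \(M_i^s\) is Zariski closed in \(M_i^s\), so it contains \(Z_i^s\).
Moreover, \(Z_i^s\) is dense in \(\varphi(J\cdot E_i)\), because \(J_0\) is dense in \(J\).
By Lemma \ref{lem:boundary}, every point of \(R\) has the form
\[
\bigl([(\varphi E_0')^{\oplus n_0}],\dots,[(\varphi E_m')^{\oplus n_m}]\bigr),\qquad E_i'\in J\cdot E_i.
\]
By Lemma \ref{lem:closed}, we have \(\Hom(\varphi E_i',\varphi E_j')\ne0\) for \((i,j)\in\Omega\).
Proposition \ref{prop:chain} then gives \(N\in J\) with \(E_0'\cong A\otimes N\) and \(E_m'\cong B\otimes N\).
Hence \(\Hom(\varphi E_0',\varphi E_m')=0\).
The slopes of these two bundles differ by \(h'\), so \(\Hom^*(\varphi E_0',\varphi E_m')=0\).
Consequently, \(\Hom^*(U,V)=0\) whenever \([U]\) and \([V]\) are the first and last coordinates of a point of \(R\).

Any two distinct points of \(\Phi(J_0)\) lie on an irreducible closed curve in \(R\).
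A smooth projective curve covering it carries families \(\cU\) and \(\cV\) representing the first and last coordinates.
By Proposition \ref{prop:rigidity}, the first coordinates of the two points lie in the same orbit.
Thus a dense subset of \(\varphi(J\cdot A)\) lies in one orbit.
Orbits are closed, so the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main_stable}]
Put \(V=\varphi(\cO_C)\).
We first show that \(V\) is free.
By Lemma \ref{lem:neighbour}, \(V\) has a free neighbour \(G\) of larger slope.
Let \(0\to V\to F\to G\to0\) be a stable extension.
By \eqref{eq:link}, \(F\) is free, and \(V\) is the only member of \(J'\cdot V\) with a nonzero morphism to \(F\).
By Proposition \ref{prop:orbits}, \(\cO_C\) is then the only member of \(J\) with a nonzero morphism to \(F_0=\varphi^{-1}F\).

Suppose that \(N'\in J'\) stabilizes \(V\).
Then \(\Hom(V,F\otimes N')\ne0\).
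Write \(\varphi^{-1}(F\otimes N')=F_0\otimes N\) with \(N\in J\).
We obtain \(\Hom(N^{-1},F_0)\ne0\), so \(N\) is trivial.
Hence \(F\otimes N'\cong F\), and \(N'\) is trivial.

By Proposition \ref{prop:orbits} and Corollary \ref{cor:orbit} (1), the formula
\[
\varphi(N)=V\otimes\lambda(N)
\]
now defines a Zariski homeomorphism \(\lambda:J\to J'\) on closed points, with \(\lambda(0)=0\).
It extends uniquely to the underlying spaces of the schemes.
In particular, \(g=g'\).
By Theorem \ref{thm:KLOS}, after replacing \(C\) by a conjugate curve we may assume that \(k=k'\) and that \(\lambda\) is an isomorphism of abelian varieties.

It remains to compare the principal polarizations \(\theta\) and \(\theta'\).
Let \(L\) be a line bundle of degree \(-h\) on \(C\).
The set \(D=\{N\in J\mid\Hom(L,N)\ne0\}\) is a prime divisor of class \(\theta\).
Its image is
\[
\lambda(D)=\{N'\in J'\mid H^0(W\otimes N')\ne0\},\qquad W=(\varphi L)^*\otimes V,
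\]
and \(W\) has slope \(h'\) by Lemma \ref{lem:alpha}.
By Theorem \ref{thm:bundles} (5), there is an integer \(e\ge1\) with \(e\,\lambda_*\theta=\rk W\cdot\theta'\) in the N\'eron--Severi group of \(J'\).
Both \(\lambda_*\theta\) and \(\theta'\) have top self-intersection \(g!\), so \(e=\rk W\).
This group is torsion-free, and hence \(\lambda_*\theta=\theta'\).
The classical Torelli theorem gives \(C\cong C'\).
\end{proof}

\section{Proof of Theorem \ref{thm:main_lattice} and its corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main_lattice}]
Conjugate varieties are isomorphic as schemes, so their lattices are isomorphic.
Conversely, suppose that \(\Th(C)\cong\Th(X)\).
The lattice is infinite, so \(X\) is not a point.

Suppose that \(\dim X\ge2\).
For distinct points \(x,y\in X\), the category \(\ang{k'(x),k'(y)}\) has exactly four thick subcategories.
This follows from the Hopkins--Neeman classification by supports \cite{Ne}, applied to an affine open set containing both points.
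So skyscraper sheaves give pointlike atoms.
Let \(Y\subset X\) be a smooth projective curve.
The direct image of a classical generator of \(\D(Y)\) generates a proper thick subcategory containing infinitely many pointlike atoms.
Finitely generated subcategories are the compact elements of the lattice, so \(\Th(C)\) would have a proper finitely generated element with the same property.
This contradicts Proposition \ref{prop:thick} (1) and Lemma \ref{lem:pointlike}.

Thus \(X\) is a curve.
Two distinct line bundles of degree zero on \(C\) give atoms which are not pointlike and whose join is proper.
By Example \ref{ex:low_genus}, no such pair of atoms exists in genus zero or one.
Hence \(X\) has genus at least two.
Now apply Proposition \ref{prop:lattice_to_stable} and Theorem \ref{thm:main_stable}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classification}]
If one of the curves has genus at least two, this is Theorem \ref{thm:main_lattice}.
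The remaining cases follow from Example \ref{ex:low_genus}.
Genus zero and genus one are distinguished by the fact that every atom is pointlike in genus one, while \(\ang{\cO_{\mathbb P^1}}\) is not pointlike.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Matsui}]
Recall from \cite{Ma} that the points of \(\tSpec\D(X)\) are the thick subcategories \(P\) for which there is a smallest thick subcategory strictly containing \(P\).
The support of an object \(E\) is \(\Supp(E)=\{P\mid E\notin P\}\).

We have \(\Supp(E)\subset\Supp(F)\) if and only if \(\ang{E}\subset\ang{F}\); see \cite{Mk1}.
Indeed, if \(E\notin\ang F\), then Zorn's lemma gives a thick subcategory maximal among those containing \(F\) and not \(E\), and this is a point of the spectrum.
A bijection as in the statement therefore identifies the partially ordered sets of finitely generated thick subcategories.
Arbitrary thick subcategories correspond to the nonempty directed, downward closed subsets of these partially ordered sets.
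Hence \(\Th(C)\cong\Th(X)\), and Theorem \ref{thm:main_lattice} applies.
The converse is clear.
\end{proof}

\begin{thebibliography}{KLOS}
\bibitem[AK]{AK} L.~\'Alvarez-C\'onsul and A.~King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. 168 (2007).
\bibitem[Ba]{Ba} P.~Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. 588 (2005).
\bibitem[BO]{BO} A.~Bondal and D.~Orlov, \emph{Reconstruction of a variety from the derived category and groups of autoequivalences}, Compositio Math. 125 (2001).
\bibitem[Br]{Br} K.~Br\"uning, \emph{Thick subcategories of the derived category of a hereditary algebra}, Homology Homotopy Appl. 9 (2007).
\bibitem[EL]{EL} A.~Elagin and V.~Lunts, \emph{Thick subcategories on curves}, Adv. Math. 378 (2021).
\bibitem[Es]{Es} E.~Esteves, \emph{Separation properties of theta functions}, Duke Math. J. 98 (1999).
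\bibitem[Fa]{Fa} G.~Faltings, \emph{Stable \(G\)-bundles and projective connections}, J. Algebraic Geom. 2 (1993).
\bibitem[GS]{GS} S.~Gratz and G.~Stevenson, \emph{Approximating triangulated categories by spaces}, Adv. Math. 425 (2023).
\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.
\bibitem[HO1]{HO} Y.~Hirano and G.~Ouchi, \emph{Prime thick subcategories on elliptic curves}, arXiv:2112.13486.
\bibitem[HO2]{HO2} Y.~Hirano and G.~Ouchi, \emph{Fourier--Mukai loci of K3 surfaces of Picard number one}, arXiv:2405.01169.
\bibitem[IM]{IM} D.~Ito and H.~Matsui, \emph{A new proof of the Bondal--Orlov reconstruction using Matsui spectra}, arXiv:2405.16776.
\bibitem[KLOS]{KLOS} J.~Koll\'ar, M.~Lieblich, M.~Olsson and W.~Sawin, \emph{What determines an algebraic variety?}, Annals of Mathematics Studies 216, Princeton University Press, 2023. See also arXiv:2003.04847.
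\bibitem[La]{La} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem[LP]{LP} J.~Le Potier, \emph{Lectures on vector bundles}, Cambridge University Press, 1997.
\bibitem[Ma]{Ma} H.~Matsui, \emph{Prime thick subcategories and spectra of derived and singularity categories of noetherian schemes}, arXiv:2102.11317.
\bibitem[Mk1]{Mk1} H.~Matsukawa, \emph{The spectrum of stable infinity categories with actions}, preprint, 2025.
\bibitem[Mk2]{Mk2} H.~Matsukawa, \emph{Proper Fourier--Mukai partners of abelian varieties and points outside the Fourier--Mukai loci in Matsui spectra}, preprint, 2025.
\bibitem[Mo]{Mo} A.~Moriwaki, \emph{Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves}, J. Amer. Math. Soc. 11 (1998).
\bibitem[Ne]{Ne} A.~Neeman, \emph{The chromatic tower for \(D(R)\)}, Topology 31 (1992).
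\bibitem[Ram]{Ram} S.~Ramanan, \emph{The moduli spaces of vector bundles over an algebraic curve}, Math. Ann. 200 (1973).
\bibitem[Ray]{Ray} M.~Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France 110 (1982).
\bibitem[Rib]{Rib} K.~Ribet, \emph{A modular construction of unramified \(p\)-extensions of \(\QQ(\mu_p)\)}, Invent. Math. 34 (1976).
\bibitem[Rin]{Rin} C.~M.~Ringel, \emph{Representations of \(K\)-species and bimodules}, J. Algebra 41 (1976).
\bibitem[Th]{Th} R.~W.~Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997).
\bibitem[Zi]{Zi} B.~Zilber, \emph{A curve and its abstract Jacobian}, Int. Math. Res. Not. IMRN (2014).
\end{thebibliography}

\end{document}
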